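# Courcelle's theorem in truly logarithmic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that linear optimization problems defined by a monadic second-order (MSO) formula $\varphi$ can be solved on structures of treewidth $k$ in deterministic space $f(\varphi,k)+O(\log n)$. The constant in the $O$ is absolute, and no tree decomposition needs to be supplied. The same bound holds for finding an optimal solution and for counting the solutions of each weight. The best previous bound was $f(\varphi,k)\cdot\log n$, even for model checking. It follows that Treewidth and Feedback Vertex Set are in para-L, which was open.

## 1. Results

Let $\mathfrak A$ be a finite relational structure and $\varphi(X_1,\dots,X_l)$ an MSO formula. We allow modular counting predicates and regard the vocabulary as part of $\varphi$. A *solution* is a tuple of sets $\bar U$ with $\mathfrak A\models\varphi(\bar U)$. Given integer weights $\omega_j(a)$, its *weight* is $\sum_j\sum_{a\in U_j}\omega_j(a)$. The *LinMSO problem* asks for the minimum weight when each $\omega_j$ is a constant $\alpha_j$.

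### Previous results

The main theorem of Kneis, Langer and Rossmanith [KLR] solves each fixed LinMSO problem in time linear in the size of a given tree decomposition of bounded width. The statement goes back to [Cou, ALS], and the decomposition can be found in linear time [Bod]. The proof in [KLR] was motivated by the memory consumption of earlier methods. The best general bounds I know are the following.

* **Space.** Elberfeld, Jakoby and Tantau [EJT] solve the decomposition, decision, optimization and counting problems in space $f(\varphi,k)\cdot\log n$. The resulting time bound is $n^{O(f(\varphi,k))}$.
* **Depth.** Bannach and Tantau [BT] place model checking in para-NC$^{2+\epsilon}$. This bound and the previous one are not known to be comparable; see [CF] for a recent discussion.
* **Time.** Lokshtanov, Panolan, Saurabh, Xue and Zehavi [LPSXZ] nearly determine the factor in front of $n$, assuming ETH. Korhonen, Lokshtanov and Saurabh [KLS] do model checking on graphs in time $O(|V|+|E|)+f(\varphi,k)$.

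The class *para-L* consists of the problems solvable in space $f(\text{parameter})+O(\log n)$. Biswas, Raman, Satti and Saurabh [BRSS] record that neither Treewidth nor Feedback Vertex Set is known to be in it. Their algorithm for the latter uses space $O(k\log n)$.

### New results

Space means work space on a deterministic Turing machine with read-only input and write-only output. Structures are nonempty and are given by listing their elements and tuples. Weights are written in unary, and $n$ is the input length. **All constants hidden by $O(\cdot)$ are absolute**, and $f$ denotes a computable function.

**Theorem 1.** Given $\mathfrak A,\varphi,k$ and the weights, one can in space
$$f(\varphi,k)+O(\log n)$$
either correctly report $\operatorname{tw}(\mathfrak A)>k$, or output the number of solutions of each weight and, if a solution exists, one of minimum weight.

This covers LinMSO, because writing out constant weights adds to $\log n$ only a term depending on the $\alpha_j$.

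**Theorem 2.** Given $\mathfrak A$ and $k$, one can in space $f(k)+O(\log n)$ either correctly report $\operatorname{tw}(\mathfrak A)>k$ or output a tree decomposition of width at most $9k+16$. There is an absolute $\varepsilon>0$ such that the space is $O(\log n)$ whenever $k\le\varepsilon\log\log n$.

**Corollary 3.** The following problems are in para-L:

* MSO$_2$ model checking, parameterized by the formula and the treewidth;
* Treewidth, Pathwidth and Feedback Vertex Set, with their standard parameters;
* testing for a planar minor, parameterized by that minor.

The space bound of Theorem 1 forces running time $f(\varphi,k)\,n^{O(1)}$, so fixed-parameter time and logarithmic space are achieved simultaneously. Since para-L $\subseteq$ para-NC$^2$, the theorem improves the model-checking bounds of both [EJT] and [BT]. The function $f$ cannot be elementary unless P = NP [FG].

The algorithm of Theorem 1 does not run in linear time. As a complement, we show by a separate algorithm that the time bound of [KLR] can also be made additive. This is a short application of the method of [KLS], who anticipated such an extension.

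**Proposition 4.** On a word RAM one can solve LinMSO, or report $\operatorname{tw}(\mathfrak A)>k$, in time $O(\|\mathfrak A\|)+f(\varphi,k,\bar\alpha)$. Here $\|\mathfrak A\|$ is the number of elements plus the total length of the tuples.

### Method and credits

We repeatedly shrink the instance by a factor $(\log n)^{\Omega(1)}$, so there are $O(\log n/\log\log n)$ rounds. Each round may therefore keep only $O(\log\log n)$ bits, too few to name a vertex. As in Reingold's algorithm [Rei], all rounds share one pointer. Each round makes its decisions from a short list of *non-adaptive* queries to the previous round. The answers are processed in memory shared by all rounds, using the interpolation technique of Cook and Mertz [CM] (compare Potechin [Pot]).

The main work is to construct such a round with exponents independent of $k$. We partition by random walks, as do the partition oracles of [KSS]. Our analysis uses entropy increments in the style of [BDKY] and min-hashing [Bro]. Searching for twins within short stretches of adjacency lists comes from [BH], and twins are also merged in [KLS]. Well-linked sets, used as in [Kor], stop the width from growing over the rounds.

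## 2. Sharing memory in a recursion

Put $L=\lceil\log_2 n\rceil$ and assume that $n$ exceeds a suitable absolute constant. Our recursive procedures use the following memory:

* $O(L)$ bits of global data, which they do not modify;
* one *pointer* of $O(L)$ bits;
* $O(L)$ bits of *scratch space*, whose contents are never needed across a call;
* one array $\tau\in\mathbb F_q^s$, where $s=\lfloor\sqrt L\rfloor$ and $q$ is a prime with $s+1<q\le 2s+2$;
* a stack of *frames* of $O(\log L)$ bits each, holding arguments and local variables.

Every procedure must work for every value of $\tau$ and restore $\tau$ on return. A *test* also restores the pointer, whereas a *move* may change it. The *height* of a procedure is the maximum number of frames it uses at once. A procedure of height $O(L/\log L)$ thus runs in space $O(L)$.

**Lemma 5.** Suppose a test of height at most $h$ returns, on argument $j$, the $j$-th bit of a string $z$.

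(a) If $|z|\le L^{O(1)}$ and $F$ is a fixed logspace function, then each bit of $F(z)$ is returned by a test of height $h+O(1)$.

(b) If $|z|\le s$ and $F:\{0,1\}^{|z|}\to\{0,1\}^{O(\log L)}$ can be evaluated in scratch space, then $F(z)$ is returned by a test of height $h+O(1)$. Here $F$ may depend on the input, the global data, the pointer and the arguments.

*Proof.* (a) The work tape of the machine for $F$ fits in a frame.

(b) Pad $z$ to length $s$ and treat one output bit at a time. The multilinear extension
$$\hat F(y)=\sum_{a\in\{0,1\}^s}F(a)\prod_j\bigl(a_jy_j+(1-a_j)(1-y_j)\bigr)$$
over $\mathbb F_q$ can be evaluated in scratch space. The polynomial $t\mapsto\hat F(z+t\tau)$ has degree at most $q-2$, so its values sum to zero. Hence
$$F(z)=-\sum_{t\ne0}\hat F(z+t\tau).$$

For each $t\neq0$, multiply the array by $t$, and then add $z_j$ to cell $j$ for $j=1,\dots,s$, obtaining $z_j$ by a call. Each call returns the correct bit and restores the array, whatever the array holds. Evaluate $\hat F$ on the array and subtract the result from an accumulator. Then subtract the $z_j$ by further calls and divide the array by $t$. Only $t$, $j$, the accumulator and the output bits already found are kept across calls. ∎

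We also use the standard fact that an absolute constant number of logspace machines can be composed in logspace.

## 3. Well-linked sets

We need three standard facts (see [Cyg, Chapter 7]) about an $N$-vertex graph that has a tree decomposition with bags of size at most $\beta$.

* **(T1)** For every vertex set $S$ there is a separation $(U_1,U_2)$ with $|U_1\cap U_2|\le\beta$ and $|S\setminus U_i|\le 2|S|/3$ for $i=1,2$.
* **(T2)** For every $K\ge1$ one can delete at most $\beta N/K$ vertices so that every component has at most $K$ vertices. (Repeatedly delete a lowest bag with more than $K$ remaining vertices in or below it, and set those vertices aside.)
* **(T3)** Some supergraph has a vertex order in which the later neighbours of each vertex form a clique of size less than $\beta$. In particular, any $N'$ vertices span at most $\beta N'$ edges.

A *hypergraph* is a finite set $E$ of edges, each with a vertex set $V(e)$. Different edges may have the same vertex set. For $A\subseteq E$ let
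$$V(A)=\bigcup_{e\in A}V(e),\qquad \partial A=V(A)\cap V(E\setminus A),\qquad \lambda(A)=|\partial A|.$$
The function $\lambda$ is symmetric and submodular. Thus both $\lambda(A\cup B)+\lambda(A\cap B)$ and $\lambda(A\setminus B)+\lambda(B\setminus A)$ are at most $\lambda(A)+\lambda(B)$.

A bipartition $(A_1,A_2)$ of $A$ is *violating* if $\lambda(A_1)<\lambda(A)$ and $\lambda(A_2)<\lambda(A)$. The set $A$ is *well-linked* if it has no violating bipartition. Singletons are well-linked.

From $\mathfrak A$ we form a hypergraph $H_0$ with edge set $E_0$, using one extra vertex $*$. Each element $a$ gives an edge $e_a$ on $\{a,*\}$. Each tuple of each relation gives an edge on its entries and $*$. If some edge has more than $k+2$ vertices, we report $\operatorname{tw}(\mathfrak A)>k$. Put
$$r=3(k+2),\qquad w=3r.$$

A partition $\mathcal P$ of $E_0$ is *good* if every part is well-linked and has $\lambda\le r$. The partition into singletons is good. The *quotient* $H_{\mathcal P}$ has one edge for each part $P$, with vertex set $\partial P$. A set of parts has the same boundary in $H_{\mathcal P}$ as its union has in $H_0$.

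A *narrow tree* for an edge set $A$ is a rooted full binary tree with leaf set $A$ in which the set of leaves below each node has $\lambda\le2r$.

A narrow tree for all edges of a hypergraph yields a tree decomposition. Give a leaf $e$ the bag $V(e)$. Give an inner node, whose children have leaf sets $A_1$ and $A_2$, the bag $\partial A_1\cup\partial A_2$. A vertex then occurs exactly on the subtree spanned by the leaves containing it. Each vertex of an inner bag lies in at least two of $\partial A_1$, $\partial A_2$ and $\partial(A_1\cup A_2)$. So inner bags have size at most $3r=w$.

**Lemma 6.** Let $\mathcal P$ be good and let $H=H_{\mathcal P}$.

(a) Every edge set $A$ of $H$ can be partitioned into at most $2^{\lambda(A)}$ well-linked sets.

(b) If a set of parts is well-linked in $H$, then its union is well-linked in $H_0$.

If moreover $\operatorname{tw}(\mathfrak A)\le k$, then:

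(c) Every well-linked set of $H$ has $\lambda\le r$.

(d) Every nonempty edge set $A$ of $H$ with $\lambda(A)\le2r$ has a narrow tree.

(e) The bipartite incidence graph of $H$ has a tree decomposition with bags of size at most $w$.

(f) Every edge set $A$ of $H$ with $\lambda(A)\ge1$ can be partitioned into at most $3\cdot16^r\lambda(A)$ well-linked sets.

*Proof.* (a) Split recursively along violating bipartitions. Each split decreases $\lambda$.

(b) Suppose the union has a violating bipartition. Choose one, $(A_1,A_2)$, that splits as few parts as possible. Suppose it splits a part $P$. As $P$ is well-linked, we may assume $\lambda(P\cap A_1)\ge\lambda(P)$. Since $P\setminus A_2=P\cap A_1$, the two inequalities for $\lambda$ give
$$\lambda(A_1\cup P)\le\lambda(A_1),\qquad \lambda(A_2\setminus P)\le\lambda(A_2).$$
This is a violating bipartition that splits fewer parts, a contradiction. So no part is split, and the set of parts is not well-linked in $H$.

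(c) By (b) it suffices to consider $A\subseteq E_0$. Make each edge of $H_0$ a clique. The resulting graph has a tree decomposition with bags of size at most $k+2$. Apply (T1) with $S=\partial A$, and partition $A$ into $A_1,A_2$ with $V(A_i)\subseteq U_i$. A vertex of $\partial A_i$ outside $U_1\cap U_2$ lies in $\partial A\setminus U_{3-i}$. Hence $\lambda(A_i)\le\frac23\lambda(A)+k+2$, and the bipartition is violating if $\lambda(A)>r$.

(d) Let $|A|\ge2$. If $A$ has a violating bipartition, split along it. Otherwise $\lambda(A)\le r$ by (c), and splitting off one edge leaves two sets with $\lambda\le2r$. Recurse.

(e) Apply (d) to the set of all edges. In the resulting tree decomposition, add each edge to the bag of its leaf.

(f) Fix a narrow tree for all edges of $H$. For each $v\in\partial A$, mark one edge of $A$ containing $v$. Let $Y$ consist of the marked leaves and their lowest common ancestors, so $|Y|<2\lambda(A)$. For $y\in Y$, let $\hat y$ be the highest ancestor of $y$, possibly $y$ itself, with the same marked leaves below it. Let $F_y$ be the set of leaves below $\hat y$ but not below $y$. The sets $F_y$ partition the unmarked leaves, and $\lambda(F_y)\le4r$.

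We claim that $\partial(A\cap F_y)\subseteq\partial F_y$. A vertex of the left side lies in an edge of $F_y$, and also in an edge outside $F_y$ or outside $A$. In the second case it belongs to $\partial A$, so it lies in a marked edge, which is outside $F_y$. This proves the claim. Now apply (a) to each $A\cap F_y$, and keep the marked edges as singletons. ∎

## 4. One round of contraction

Let $b\ge w$ be an integer, to be fixed in Section 5, and put
$$D=b^3,\qquad T=D^5,\qquad K=D^{12},\qquad M=K^6,\qquad \gamma=4D+2+2M.$$
Assume $M\le L$. Let $\mathcal P$ be a good partition with $m>\gamma^{18}$ parts, and let $H=H_{\mathcal P}$. Every edge of $H$ contains $*$ and has at most $r$ vertices.

A *dart* is a pair $(e,v)$ with $v\in V(e)$. Let $\Omega$ be the set of darts and $N=|\Omega|$, so $m\le N\le rm$. A *presentation* of $H$ consists of:

* distinct names for the darts, of a common length $O(L)$, by which we order the darts;
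* a permutation $\pi$ of $\Omega$ whose cycles are the sets of darts with a common edge;
* a permutation $\sigma$ of $\Omega$ whose cycles are the sets of darts with a common vertex.

Fix a presentation. Permutations act on the right. A vertex is *heavy* if it has more than $D$ darts, and *light* otherwise. Let $\rho$ be the permutation that agrees with $\sigma$ at light vertices and fixes the darts at heavy vertices. Words over the three-letter alphabet $\Sigma=\{1,\pi,\rho\}$ act on $\Omega$, with $1$ acting as the identity.

### 4.1 Two pseudorandom objects

**Lemma 7.** In space $b^{O(1)}$ one can find words $W_1,\dots,W_M\in\Sigma^T$ with the following property. Take any deterministic automaton over $\Sigma$ with at most $K+1$ states, any two of its states, and any $t\le T$. Then the fraction of the $W_j$ whose length-$t$ prefix leads from the first state to the second is within $K^{-2}$ of the corresponding fraction of all words in $\Sigma^t$.

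*Proof.* There are at most $(T+1)(K+1)^{3K+5}$ conditions. For independent random words, each fails with probability at most $2e^{-2K^2}$ by Hoeffding's inequality. So a suitable list exists, and exhaustive search finds it. ∎

**Lemma 8.** Let $1/L\le\nu\le1$, and consider bit strings of a fixed length $O(L)$. There is a family of sets $R$ of such strings, indexed by seeds of $O(\log L)$ bits and with membership decidable in scratch space, such that for a random seed
$$\Pr[u\in R]\le2\nu,\qquad \Pr[I\cap R=\emptyset]=O\!\left(\frac1{\nu|I|}\right)$$
for every string $u$ and every set $I$ with $1\le|I|\le L$.

We call $R$ a *sample of rate $\nu$*.

*Proof.* Fix a prime $p\in[L^4,2L^4]$ and read strings as polynomials over $\mathbb F_p$ with coefficients $0$ and $1$. The seed is $(\xi,a,a')\in\mathbb F_p^3$. Put $u$ in $R$ if the residue of $a\,u(\xi)+a'$ is less than $\lceil\nu p\rceil$. This event has probability between $\nu$ and $2\nu$.

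The values $u(\xi)$ for $u\in I$ are distinct except with probability $O(|I|^2L/p)=O(1/L)$. Given such a $\xi$, the events $u\in R$ are pairwise independent. Chebyshev's inequality then bounds the probability that none occurs by $1/(\nu|I|)$. Finally, $1/L\le1/(\nu|I|)$. ∎

### 4.2 The construction

A *round seed* specifies a number $0\le t<T$, a sample $R_1$ of rate $D/M$ from the pairs (dart name, integer in $[1,M]$), and a sample $R_2$ of rate $1/b$ from the dart names. It has $O(\log L)$ bits. Let $u_j$ be the length-$t$ prefix of $W_j$.

**Step 1: centres.** For $x\in\Omega$ put
$$\mu_x(y)=\frac{|\{j:xu_j=y\}|}{M},\qquad S_x=\{(y,a):1\le a\le M\mu_x(y)\}.$$
Let $c(x)$ be the first coordinate of the lexicographically least member of $S_x\cap R_1$. If there is none, let $c(x)=x$. The *centre* of an edge is $c(x)$ for its least dart $x$.

**Step 2: cells.** A *cluster* is the set of all edges with a given centre. Let $X$ be the set of vertices that occur in more than one cluster. A *cell* is a class of the equivalence relation on edges generated by "sharing a vertex outside $X$". Each cell $C$ lies in one cluster, and $\partial C=V(C)\cap X$.

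**Step 3: groups.** Cells $C$ and $C'$ are *close twins* if $\partial C=\partial C'$ and they have darts $x$ and $x'$ with $x'=x\sigma^i$ for some $|i|\le D$. Each cell is its own close twin. Name each cell by its least dart, and call it *sampled* if this name is in $R_2$. The *leader* of $C$ is its least sampled close twin, or $C$ itself if it has none. A *group* is the union of all cells with a given leader.

**Step 4: new parts.** Partition each group into as few sets as possible, each well-linked in $H$ and with $\lambda\le r$. This is feasible because singletons qualify. Break ties lexicographically, ordering edges by their least darts.

By Lemma 6(b), the result is a good partition $\mathcal P^+$ that coarsens $\mathcal P$. This holds for every seed, whatever the treewidth.

We present its quotient as follows. A new dart $(A,v)$ takes the name of the least old dart at $v$ whose edge lies in $A$. The new darts thus form a subset $\Omega^+\subseteq\Omega$. Let $\pi^+$ run cyclically, in increasing order, through the darts of each new part. Let $x\sigma^+$ be the first member of $\Omega^+$ among $x\sigma,x\sigma^2,\dots$.

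### 4.3 The construction is local

Let $\Gamma$ be the following list of $\gamma$ permutations:
$$\pi^i,\ \sigma^i\quad(|i|\le D),\qquad u_j,\ u_j^{-1}\quad(1\le j\le M).$$
It contains the identity and is closed under inverses. An *address of length $j$* is a sequence of $j$ members of $\Gamma$. A dart $y$ is *within distance $j$* of $x$ if $y=xu$ for such an address $u$. This relation is symmetric.

The *$j$-view* of $x$ is the bit string that records, for all addresses $u,u'$ of length $j$:

* whether $xu$ is less than, equal to, or greater than $xu'$;
* whether $xu$ and $xu'$ have the same vertex;
* whether $xu\in R_2$, and whether $(xu,a)\in R_1$ for each $a\le M$.

The *view* is the $30$-view. It has $b^{O(1)}$ bits and contains no dart names.

**Lemma 9.** Every cluster and every group has at most $\gamma^{18}$ edges. From the view of $x$ one can compute in space $b^{O(1)}$:

(i) whether $x\in\Omega^+$;

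(ii) an address leading from $x$ to the least new dart of the new part that contains the edge of $x$;

(iii) if $x\in\Omega^+$, addresses leading from $x$ to $x\pi^+$ and to $x(\pi^+)^{-1}$.

All these addresses have length $30$.

*Proof.* The $(i+j)$-view of $x$ contains the $j$-view of every dart within distance $i$. If all darts of an edge set $B$ lie within distance $j$, then the $(j+1)$-view determines $\partial B$. Indeed, $v\in\partial B$ exactly when some dart $y$ of $B$ at $v$ has $y\sigma$ outside $B$. We now follow the construction.

1. The darts of the edge of $x$ lie within distance 1, and its centre lies within distance 2. The 2-view determines them.
2. The cluster of $x$ therefore lies within distance 4 and is determined by the 6-view. Its vertices in $X$ are exactly its boundary. So the 6-view also determines the cell of $x$ and the boundary of that cell.
3. Each close twin of this cell has a dart within distance 5, and hence lies within distance 9. The 11-view determines the close twins and the leader.
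4. The group of $x$ therefore lies within distance 18. The 29-view determines the group, the boundaries of all its subsets, and hence the outcome of Step 4.

Each step, and then each of (i)–(iii), can be carried out by exhaustive search in space polynomial in the length of the view. ∎

Since $m>\gamma^{18}$, every cell, group and new part is a proper subset of the edges of $H$. Each of them therefore has $*$ in its boundary.

### 4.4 Some seed shrinks the partition

In this subsection we assume $\operatorname{tw}(\mathfrak A)\le k$. Averages over $x$ are uniform on $\Omega$.

**Lemma 10.** There are $t$ and $R_1$ for which $|X|=O(rN/D)$.

*Proof.* **Walks usually stay in a small set.** Consider the graph on $\Omega$ that joins $x$ to $x\pi$ and to $x\rho$. In the decomposition of Lemma 6(e), delete the heavy vertices, and replace each edge and each light vertex by its darts. This gives a tree decomposition of our graph with bags of size at most $wD\le D^2$.

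By (T2), deleting a set $Z$ of at most $ND^{-10}$ darts leaves components of size at most $K$. Call these components, and the singletons from $Z$, *pieces*.

Let $\eta_x$ be the probability that the walk from $x$ along a uniformly random word in $\Sigma^T$ ever leaves the piece of $x$. A step between different pieces starts or ends in $Z$. The uniform distribution is stationary, because the letters are permutations. Hence
$$\mathbb E_x\,\eta_x\le2TD^{-10}=2/T.\tag{1}$$

**Adjacent darts have similar walk distributions.** Let $P_t^x$ be the distribution of the walk after $t$ steps, and let $h_t$ be its Shannon entropy averaged over $x$. Conditioning on whether the walk leaves its piece gives
$$h_T\le\ln2+\ln K+(\mathbb E_x\eta_x)\,T\ln3=O(\log D).$$
Since $h_0=0$, some $t<T$ satisfies $h_{t+1}-h_t\le h_T/T=O(D^{-4})$. Fix this $t$.

We have $P_{t+1}^x=\frac13\sum_{g\in\Sigma}P_t^{xg}$, and $xg$ is uniform when $x$ is. Therefore
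$$h_{t+1}-h_t=\tfrac13\sum_{g\in\Sigma}\mathbb E_x\,\mathrm{KL}\bigl(P_t^{xg}\,\big\|\,P_{t+1}^x\bigr).$$
By the Pinsker and Cauchy–Schwarz inequalities, $\mathbb E_x\|P_t^{xg}-P_{t+1}^x\|_1=O(D^{-2})$ for each $g\in\Sigma$. As $1\in\Sigma$, the triangle inequality gives
$$\mathbb E_x\|P_t^{x}-P_t^{xg}\|_1=O(D^{-2}).\tag{2}$$

**The listed words suffice.** Apply Lemma 7 to the automaton formed by the piece of $x$ and an absorbing state, entered when the walk leaves the piece. On the states of the piece, the two distributions differ by at most $1/K$ in total. The absorbing state has mass at most $\eta_x$ under random words, and at most $\eta_x+K^{-2}$ under the listed words. Thus $\|\mu_x-P_t^x\|_1\le2\eta_x+2/K$.

Put $\delta_{x,g}=\|\mu_x-\mu_{xg}\|_1$. By (1) and (2), $\mathbb E_x\delta_{x,g}=O(D^{-2})$.

**Similar distributions give equal centres.** The sets $S_x$ and $S_{xg}$ have size $M$, and their symmetric difference has size $M\delta_{x,g}$. If $R_1$ meets their intersection and avoids their symmetric difference, then $c(x)=c(xg)$. When $\delta_{x,g}\le1$, the intersection has size at least $M/2$, so Lemma 8 gives
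$$\Pr[c(x)\ne c(xg)]\le2D\,\delta_{x,g}+O(1/D).$$
This bound is trivial when $\delta_{x,g}>1$. Averaging, we find $R_1$ for which only $O(N/D)$ pairs $(x,g)$ have $c(x)\neq c(xg)$.

Finally, there are at most $N/D$ heavy vertices. If a light vertex $v$ is in $X$, then $c$ is non-constant on the $\rho$-cycle of $v$ or on the $\pi$-cycle of an edge containing $v$. There are $O(N/D)$ such cycles, and each accounts for at most $r$ vertices. ∎

**Lemma 11.** Some round seed gives $|\mathcal P^+|\le2^{O(r)}m/b$.

*Proof.* Fix $t$ and $R_1$ as in Lemma 10. This fixes the cells. Let $J$ be the bipartite graph joining each cell $C$ to the vertices of $\partial C\subseteq X$. It arises from the incidence graph of $H$ by contracting each cell together with its vertices outside $X$. These sets are connected, so $J$ is a minor of the incidence graph. By Lemma 6(e), (T3) applies to $J$ with $\beta=w$. Fix the supergraph and the order that it provides.

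Define the *anchor* of a cell boundary $S$ to be its earliest vertex $v$. Each $v$ is the anchor of at most $2^w$ distinct boundaries. To see this, let $S=\partial C$.

* If $v$ precedes $C$, then $C$ is a later neighbour of $v$. This leaves fewer than $w$ possibilities for $S$.
* Otherwise $S$ consists of later neighbours of $C$, so it is a clique. Then $S\setminus\{v\}$ is a set of later neighbours of $v$, which leaves at most $2^{w-1}$ possibilities.

Call a cell *lonely* if it has fewer than $b^2$ close twins. For each $v\in X$, cut its $\sigma$-cycle into at most $\deg(v)/D+1$ intervals of at most $D$ darts. Charge a lonely cell $C$ to the pair consisting of $\partial C$ and an interval that contains a dart of $C$ at the anchor of $\partial C$. Cells charged to the same pair are close twins of each other, so there are fewer than $b^2$ of them. The number of lonely cells is therefore at most
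$$2^wb^2\,(N/D+|X|)\le2^{O(r)}N/b.$$

Now choose $R_2$ at random. By Lemma 8, a cell is sampled with probability at most $2/b$. A cell that is not lonely has no sampled close twin with probability $O(1/b)$, by the same lemma applied to $b^2$ of its close twins. Every leader is sampled or has no sampled close twin. So for some $R_2$, the set $\mathcal L$ of leaders has size at most $2^{O(r)}N/b$.

A group with leader $C$ has its boundary inside $\partial C$. The edge bound in (T3) therefore gives
$$\sum_{\text{groups }A}\lambda(A)\le\sum_{C\in\mathcal L}\lambda(C)\le w\,(|\mathcal L|+|X|)\le2^{O(r)}N/b.$$
By Lemma 6(c) and (f), Step 4 splits a group $A$ into at most $3\cdot16^r\lambda(A)$ parts. The lemma follows because $N\le rm$. ∎

## 5. All rounds in logarithmic space

Choose an absolute integer $\kappa$ such that $b^\kappa$ bounds $\gamma^{18}$, the length of a view, and the space used in Lemmas 7 and 9. Put
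$$b=\lfloor L^{1/(4\kappa)}\rfloor,\qquad d=\lfloor L^{1/4}\rfloor,$$
so that $b^\kappa\le d$. There is an absolute $\varepsilon>0$ such that, for large $n$ and $k\le\varepsilon\log\log n$, we have $b\ge w$ and the bound of Lemma 11 is at most $m/\sqrt b$.

**Proposition 12.** For such $n$ and $k$, one can in space $O(L)$ either correctly report $\operatorname{tw}(\mathfrak A)>k$, or output a narrow tree for $E_0$ with a set of *major* nodes such that:

1. the root and all leaves are major;
2. every path from the root to a leaf has $O(L/\log L)$ major nodes;
3. for each inner node, its *frontier*, meaning the set of its nearest major proper descendants, has size at most $d$.

*Proof.* Let $\mathcal P_0$ be the partition into singletons. Name its darts by pairs (edge index, vertex index), and let $\pi_0$ and $\sigma_0$ run through their cycles in increasing order. While $|\mathcal P_i|>d$, choose a round seed and let $\mathcal P_{i+1}=\mathcal P_i^+$, with presentation $(\Omega_{i+1},\pi_{i+1},\sigma_{i+1})$. At every level, the vertex of a dart can be read from its name. The words $W_j$ and the chosen seeds are global data. The partitions are never stored.

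**Navigation.** We construct moves that replace a pointer $x\in\Omega_i$ by its image under $\pi_i^{\pm1}$ or $\sigma_i^{\pm1}$. At level 0 this is done in scratch space. Suppose the level-$i$ moves have height at most $h$. Each of the following then has height $h+O(1)$.

1. *The moves $\pi_i^j$ and $\sigma_i^j$ for $|j|\le D$.* Use a counter.
2. *Comparing the names, or the vertices, of $xu$ and $xu'$,* whenever moves for $u^{\pm1}$ and $u'^{\pm1}$ are available. For each bit position, apply $u$, read that bit of the pointer, and apply $u^{-1}$. Then do the same with $u'$. A bit position takes $O(\log L)$ bits to store.
3. *The moves $\rho_i^{\pm1}$.* The vertex of $x$ is light exactly when $x\sigma_i^j=x$ for some $1\le j\le D$. Test this, and apply $\sigma_i^{\pm1}$ if it holds.
4. *The moves $u_j^{\pm1}$,* executed letter by letter. These give moves for every address of length 30 and for its inverse. Such an address takes $O(\log L)$ bits.
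5. *A test for any specified bit of the view.* Use items 2 and 4. For a sample bit, move to the dart concerned, decide membership in scratch space, and move back.
6. *Tests for (i)–(iii) of Lemma 9.* The view has at most $d\le s$ bits, so Lemma 5(b) applies. To define the function on strings that are not views, return a default value if the computation of Lemma 9 fails, exceeds its space bound or loops.

Item 6 followed by item 4 gives the moves $\pi_{i+1}^{\pm1}$. It also gives a move $\mathrm{up}_i$ to the dart described in Lemma 9(ii). For $\sigma_{i+1}^{\pm1}$, apply $\sigma_i^{\pm1}$ repeatedly until the pointer is again in $\Omega_{i+1}$. This loop terminates and needs no counter.

Each level thus adds an absolute constant to the height, and the level-$i$ moves have height $O(i+1)$.

**Choosing the seeds.** Suppose the seeds of the earlier rounds are fixed, and consider a candidate seed for round $i$. To identify the part of $\mathcal P_{i+1}$ containing $e\in E_0$, load $(e,*)$ into the pointer and apply $\mathrm{up}_0,\dots,\mathrm{up}_i$. Comparing the results for pairs of edges, we can count the parts. This takes $O(L)$ additional bits, used only outside the recursion.

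Take the first seed with $|\mathcal P_{i+1}|\le|\mathcal P_i|/\sqrt b$. If there is none, report $\operatorname{tw}(\mathfrak A)>k$, which is correct by Lemma 11. There are $O(L/\log b)=O(L/\log L)$ rounds. Hence the seeds and the stack both take $O(L)$ bits, and all the partitions can be output in space $O(L)$.

**Building the tree.** A second logspace machine reads these partitions. Their distinct parts, together with $E_0$, form a tree under inclusion, of depth $O(L/\log L)$. Its nodes will be the major nodes. Each has $\lambda\le r$, and each has at most $d$ children by Lemma 9 and the stopping rule.

The children of an inner node are parts of a single good partition. Connect the node to them by the first narrow tree for this set of parts. Exhaustive search is possible because a candidate has $O(d\log d)$ bits and boundary sizes are computable in logspace. If there is no narrow tree, report $\operatorname{tw}(\mathfrak A)>k$, which is correct by Lemma 6(d). ∎

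*Proof of Theorem 2.* If Proposition 12 does not apply, then $n$ is bounded by a computable function of $k$, and we use brute force. Otherwise, convert the narrow tree to a tree decomposition as in Section 3. Every bag has size at most $3r=9k+18$ and contains $*$. Deleting $*$ leaves width at most $9k+16$. ∎

## 6. Optimization and counting

We use two published results.

**Composition of types** ([Cou]; see also [Mak]). Consider structures in which $X_1,\dots,X_l$ are interpreted and which have a *boundary*, that is, a tuple of at most $\beta$ distinct elements. From $\varphi$ and $\beta$ one can compute a finite set $\Theta$ of *types* with the following properties.

* Every such structure has a computable type. From the type one can compute whether $\varphi$ holds, which boundary elements lie in which $X_j$, and the type obtained by shortening the boundary.
* Suppose two structures intersect only in elements of both boundaries, and agree on the $X_j$ there. Give their union a boundary drawn from the two boundaries. Then its type is computable from the two types and the pattern of equalities among the three boundary tuples.

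**Arithmetic** [CDL, HAB]. Given distinct primes in unary and a residue modulo each, one can compute in logspace the binary expansion of the least nonnegative integer with these residues. Division with remainder of binary integers is also in logspace.

*Proof of Theorem 1.* Take $\beta=2r$. If $n$ is below a suitable computable function of $(\varphi,k)$, use brute force. We may therefore assume that Proposition 12 applies and that $|\Theta|\le L^{1/8}$. We may also assume that all operations on types, and computing the type of a structure with at most $k+1$ elements, take space at most $L$. It remains to give a logspace algorithm whose input includes the tree of Proposition 12.

**A recurrence.** For a node $u$, let $E_u$ be the set of leaves below it. Let $\mathfrak A_u$ have universe $V(E_u)\setminus\{*\}$ and the tuples whose edges lie in $E_u$. Its boundary is $\partial E_u\setminus\{*\}$, in increasing order. For an assignment $\bar U$ in $\mathfrak A_u$, define the shifted weight
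$$\mathrm{wt}_u(\bar U)=\sum_{a:\,e_a\in E_u}\Bigl(n+\sum_{j:\,a\in U_j}\omega_j(a)\Bigr)\in[0,2n^2].$$
At the root, this exceeds the true weight by $n$ times the number of elements. Put $y=2^{n^2+1}$ and
$$Z_u(\theta)=\sum_{\bar U\text{ of type }\theta}y^{\mathrm{wt}_u(\bar U)}.$$
There are fewer than $y$ assignments. So the $j$-th digit of $Z_u(\theta)$ in base $y$ counts the assignments of type $\theta$ and shifted weight $j$. Moreover, $\sum_\theta Z_u(\theta)<2^{n^5}$.

Let $u$ have children $u'$ and $u''$. Assignments at $u$ correspond bijectively to pairs of assignments at the children that agree on shared elements. Shared elements lie in both boundaries, so agreement is determined by the types. Shifted weights add. Hence
$$Z_u(\theta)=\sum Z_{u'}(\theta')\,Z_{u''}(\theta''),\tag{3}$$
where the sum runs over the agreeing pairs $(\theta',\theta'')$ that compose to $\theta$ at $u$. This condition can be decided in scratch space.

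**Evaluation modulo a prime.** Let $p$ be one of the first $n^5$ primes, stored as global data. We construct a test that, with the pointer at $u$, returns a specified bit of $Z_u(\theta)\bmod p$. At a leaf, this is computed directly in scratch space.

At an inner node $u$, let $u_1,\dots,u_{d'}$ be the frontier, and put $z_{i,\theta'}=Z_{u_i}(\theta')\bmod p$. A bit of $z_{i,\theta'}$ is obtained by moving to $u_i$, calling the test recursively, and moving back. To return, it suffices to remember the distance moved, which is at most $d$.

Expanding (3) down to the frontier expresses $Z_u(\theta)$ as a polynomial $\Phi$ in the $Z_{u_i}(\theta')$. A choice of types on the frontier determines the types above it. So $\Phi$ is a sum of at most $|\Theta|^{d}$ monomials of degree at most $d$. The integer $Y=\Phi(z)$ therefore satisfies
$$Y\equiv Z_u(\theta)\pmod p,\qquad 0\le Y\le(|\Theta|\,p)^d<2^{L^2}.$$

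Let $p'$ range over the first $L^2$ primes, each of which has $O(\log L)$ bits. We build three layers of tests.

1. Lemma 5(a) gives tests for the bits of $z_{i,\theta'}\bmod p'$.
2. For fixed $p'$, these residues have $O(d\,|\Theta|\log L)\le s$ bits in total. From them, $Y\bmod p'$ can be computed in scratch space by evaluating (3) modulo $p'$ from the frontier up to $u$. Lemma 5(b) thus gives a test for $Y\bmod p'$.
3. The primes $p'$ in unary, the residues $Y\bmod p'$, and $p$ in binary form a string of length $L^{O(1)}$. By the arithmetic facts, $Y\bmod p$ is a logspace function of this string. Lemma 5(a) gives a test for each of its bits.

The height grows by an absolute constant per major node. So the test has height $O(L/\log L)$ and runs in space $O(L)$.

**Counting.** Run this test for all $p$ and apply Chinese remaindering once more. We obtain in logspace the digits of every $Z_u(\theta)$. In the same way we obtain the digits of the sum of $Z_{\mathrm{root}}(\theta)$ over the types in which $\varphi$ holds. The latter digits are the required counts.

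**An optimal solution.** Call $(u,\theta,j)$ *feasible* if the $j$-th digit of $Z_u(\theta)$ is nonzero. At the root, consider the feasible triples in whose type $\varphi$ holds, and choose the first one with minimum $j$.

Given the triple $(u,\theta,j)$ at an inner node, choose the lexicographically first feasible triples at its children whose types agree and compose to $\theta$, and whose weights sum to $j$. At a leaf, choose the first assignment that realizes its triple. By induction, the leaf assignments combine to an optimal solution.

To output the memberships of an element $a$, recompute these choices along the path from the root to $e_a$, storing only the current triple. ∎

*Proof of Corollary 3.* MSO$_2$ on a graph is MSO on its incidence structure, whose treewidth is larger by at most one. For model checking, apply Theorem 1 with $k=0,1,2,\dots$ until it gives an answer.

Each of the other properties has an MSO$_2$ sentence computable from the parameter. For treewidth and pathwidth this follows from [LA, Lag]. In each case, a report that the treewidth exceeds a suitable computable bound also settles the answer. Indeed, treewidth is at most pathwidth, and at most the feedback vertex number plus one. Graphs of sufficiently large treewidth contain any given planar graph as a minor [RS]. ∎

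## 7. The additive time bound

We use the following theorem of [KLS]. Given a graph with $N$ vertices and $m$ edges, and integers $k$ and $1\le s\le N$, one can in time $O(N+m)$ either report treewidth greater than $k$ or find a tree decomposition with at most $N/s$ nodes. Its inner bags have size at most $\beta=2^{O(k)}$, and its leaf bags have size at most $s\beta$.

*Proof of Proposition 4.* Encode $\mathfrak A$ as a vertex-labelled graph $G$, with a vertex for each element, each tuple, and each position in a tuple. Join each position to its tuple and to its entry. Then $G$ has size $O(\|\mathfrak A\|)$ and treewidth at most $\operatorname{tw}(\mathfrak A)+2$. Translate $\varphi$ so that its free variables range over sets of element vertices.

Apply the theorem to $G$ with width bound $k+2$ and a number $s\ge\beta$ that depends only on $(\varphi,k)$ and is fixed below. We may assume that $N$ is large in terms of $(\varphi,k,\bar\alpha)$, since otherwise brute force suffices.

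Root the decomposition at an inner node. The *adhesion* of a node is the intersection of its bag with its parent's bag, and is empty at the root. Adhesions have size at most $\beta$, so the total size of the bags is at most $N+\beta N/s=O(N)$. Assign each vertex to its highest bag, and each edge to the lower of the bags assigned to its ends.

For each node, consider the graph formed by the bags in its subtree and the edges assigned to them, with the adhesion as boundary. Its *table* gives, for each type, the minimum weight of an assignment of that type, counting only vertices outside the boundary.

At a leaf, renumber the bag using one reusable array, and list its labels, its boundary and its assigned edges. The number of possible lists is bounded in terms of $(\varphi,k)$. Precompute all their tables and store them in a trie. The lists have total length $O(\|\mathfrak A\|)$, so pointers to all leaf tables are found in that time.

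At an inner node, start with the bag and its assigned edges, taking the whole bag as boundary. Add the children one at a time by the $(\min,+)$ form of (3). Then shorten the boundary to the adhesion and add the weights of the vertices removed from it, which the type determines.

This costs at most $g(\varphi,k)$ per node and per child, for a computable $g$ independent of $s$. With $s=\max(\beta,g(\varphi,k))$, the total is $O(N)$. The table at the root gives the optimum. ∎
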